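\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{Proposition}{Proposition}[section]
\newtheorem{Lemma}[Proposition]{Lemma}
\newtheorem{Corollary}[Proposition]{Corollary}
\newtheorem{Definition}[Proposition]{Definition}
\newcommand{\Sk}{\mathsf S}
\newcommand{\Cc}{\mathsf C}
\newcommand{\Ll}{\mathsf L}
\newcommand{\atl}{\mathsf{aTL}}
\newcommand{\kk}{\Bbbk}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}

\title{\bf Simplicity of Kauffman bracket skein algebras\\ from uncoiled Wenzl--Jones projectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Kauffman bracket skein algebras are algebras of curves on surfaces that quantise the $SL_2$ character varieties. At roots of unity, they have large centres and many ideals. In this paper, we prove that for every other value of the parameter, and over any field, the skein algebra of a closed surface of genus $g\ge2$ is simple. We also show that its non-zero modules have Gelfand--Kirillov dimension at least $3g-3$. Both results extend to surfaces with boundary, provided that the weights of the boundary loops avoid an explicit family of resonances. The proof inserts the Wenzl--Jones projectors of the uncoiled affine Temperley--Lieb algebras along the curves of a pants decomposition. Once their denominators are cleared, they produce ladder operators whose products factorise completely.
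\end{abstract}

\tableofcontents

\section{Introduction}

The skein algebra $\Sk(\Sigma)$ of an oriented surface describes the product of curves drawn on $\Sigma$, with the crossings resolved by the Kauffman bracket with parameter $A$. It was introduced by Przytycki and Turaev \cite{P91,T91}, and it quantises the $SL_2$ character variety of the surface \cite{BFK99}. If $A$ is a root of unity, it is finite over its centre, and its representations are largely governed by this variety \cite{BW16,FKL19}.

For the other values of $A$, a basic question is whether the skein algebra of a closed surface has any non-trivial two-sided ideal. For the torus, the answer over $\mathbb C$ is negative, because the algebra is the fixed ring of an outer involution of a simple quantum torus \cite{FG00}. In higher genus, Przytycki and Sikora showed that $\Sk(\Sigma)$ is a Noetherian domain with trivial centre \cite{PS19}. L\^e proved that it acts faithfully on the skein module of a handlebody \cite{L21}. Detcherry and Santharoubane embedded it in a localised quantum torus \cite{DS25}, using the description of curves as difference operators that also appears in \cite{MP15}. These results do not rule out ideals, since an ideal may disappear after localisation. The classical limit even offers a candidate, as the reducible characters form a proper Poisson subvariety. To the best of our knowledge, the question has remained open in every genus $g\ge2$. We show here that there are no such ideals.

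Our tool comes from the work of Langlois-R\'emillard and Morin-Duchesne \cite{LM23}. The affine Temperley--Lieb algebra $\atl_n(\beta)$ has a family of one-dimensional modules labelled by a twist. They isolated these modules in finite quotients, the uncoiled algebras, and constructed the corresponding Wenzl--Jones projectors, whose coefficients are rational in the twist. Now a curve that crosses an annulus of $\Sigma$ in $n$ strands can be decorated by any element of $\atl_n(\beta)$. If we decorate it by the projector with its denominators cleared, we obtain a ladder operator for the core of the annulus. It lies in the skein algebra itself rather than in a localisation. The denominators turn out to cancel precisely the double poles of the recoupling coefficients, so these operators can be used at every point of the spectrum, including the singular ones.

The last step follows a pattern known from other algebras with a large commutative subalgebra, notably those of Musson and Van den Bergh \cite{MV98} and the Galois orders of Futorny and Ovsienko \cite{FO10}. One shows that an ideal meets the subalgebra, and then translates its zero set inside a chamber of a hyperplane arrangement. For a closed surface, all the hyperplanes pass through the origin, and so the zero set cannot be confined.

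\paragraph{A note on conventions.}
Throughout, $\kk$ is a field with algebraic closure $\bar\kk$, and $A\in\kk^\times$ is not a root of unity. In particular, $\kk$ is infinite. We set
\begin{equation}
q=A^2,\qquad \lambda(z)=-z-z^{-1},\qquad \beta=\lambda(q),\qquad [m]=\frac{q^m-q^{-m}}{q-q^{-1}}.
\end{equation}
We write $f\doteq f'$ if two Laurent polynomials differ by a non-zero constant times a monomial.

\paragraph{Main results.}
The main results are: (i) the product formula for the ladder operators in Proposition~\ref{prop:W}; (ii) the simplicity of $\Sk(\Sigma)$ for all closed surfaces of genus $g\ge2$, and of its non-resonant central quotients for surfaces with boundary, in Proposition~\ref{prop:simple}; (iii) the extension of L\^e's faithfulness theorem to all three-manifolds with non-zero skein module in Corollary~\ref{cor:faithful}; and (iv) the Bernstein inequality of Proposition~\ref{prop:GK}.

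\paragraph{Outline.}
Section~\ref{sec:def} recalls the skein algebras and their relation with $\atl_n(\beta)$. We construct the ladder operators in Section~\ref{sec:WJ} and describe their products in Section~\ref{sec:W}. The recoupling calculation behind the product formula is given in Appendix~\ref{app}. Section~\ref{sec:ideals} contains the applications to ideals and modules, and Section~\ref{sec:concl} some closing remarks.

\section{Skein algebras and affine Temperley--Lieb algebras}\label{sec:def}

\subsection{Definition of the algebras}

Let $\Sigma$ be a compact connected oriented surface of genus $g$ with $b$ boundary components, and assume that
\begin{equation}
r=3g-3+b\ge1 .
\end{equation}
The algebra $\Sk=\Sk(\Sigma)$ is spanned over $\kk$ by the isotopy classes of framed links in $\Sigma\times[0,1]$. A crossing equals $A$ times one smoothing plus $A^{-1}$ times the other, and a trivial loop equals $\beta$. The product is given by stacking. A \emph{multicurve} is an isotopy class of disjoint non-contractible simple closed curves on $\Sigma$. The multicurves form a basis of $\Sk$ \cite{P91,PS19}.

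We denote the curves parallel to the boundary by $\gamma_{r+1},\dots,\gamma_{r+b}$. They are central. Moreover, $\Sk$ is free over the polynomial ring that they generate, with a basis made of the multicurves with no component parallel to the boundary.

\begin{Definition}
Let $w\in(\bar\kk^\times)^b$ be such that each $\lambda(w_j)$ is in $\kk$. We denote by $\Sk_w$ the quotient of $\Sk$ by the relations $\gamma_{r+j}=\lambda(w_j)$. We say that $w$ is \textbf{non-resonant} if
\begin{equation}\label{eq:nonres}
\prod_{j=1}^b w_j^{2\epsilon_j}\ne q^{2s}\qquad\text{for all }\epsilon\in\{-1,0,1\}^b\text{ and all }s\in\Z\setminus\{0\}.
\end{equation}
\end{Definition}

For a closed surface, \eqref{eq:nonres} holds automatically and $\Sk_w=\Sk$.

\subsection{Pants decompositions}

We fix disjoint curves $\gamma_1,\dots,\gamma_r$ that cut $\Sigma$ into pairs of pants, along with disjoint annuli around them. The subalgebra $\Cc=\kk[\gamma_1,\dots,\gamma_{r+b}]$ is a polynomial ring. We view its elements as Laurent polynomials in $z=(z_1,\dots,z_{r+b})$ by setting $\gamma_i=\lambda(z_i)$.

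The \emph{degree} of a multicurve is the vector $n\in\Z_{\ge0}^{r+b}$ of its geometric intersection numbers with the curves $\gamma_i$. Thus $n_i=0$ for $i>r$. We use the Dehn--Thurston theorem \cite[Sect.~1.2]{PH92} in the following form. Such a vector $n$ is a degree if and only if its sum over the three cuffs of each pair of pants is even. Fix a multicurve $\alpha_n$ of degree $n$ with no component parallel to any $\gamma_i$, which crosses the $i$-th annulus in $n_i$ through-lines. Every multicurve of degree $n$ is then obtained from $\alpha_n$ in exactly one way, by shifting the through-lines by $t_i\in\Z$ positions for each $i$ with $n_i>0$, and by adding $t_i\ge0$ copies of $\gamma_i$ for each $i$ with $n_i=0$.

We order the degrees componentwise. The span of the multicurves of degree at most $n$ is denoted by $\Sk_{\le n}$, and the span of those among them whose degree is not $n$ by $\Sk_{<n}$.

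To a pair of pants with cuffs $\gamma_i,\gamma_j,\gamma_k$, two of which may coincide, we attach the four linear forms
\begin{equation}\label{eq:forms}
x_i+x_j+x_k,\qquad -x_i+x_j+x_k,\qquad x_i-x_j+x_k,\qquad x_i+x_j-x_k .
\end{equation}
Below, $\ell$ runs over the list of these forms for all the pairs of pants. We write $z^\ell$ for the corresponding monomial, for instance $z_i^{-1}z_jz_k$ for the second form, and $zq^n$ for the vector with entries $z_iq^{n_i}$.

\subsection{Braid transfer matrices}

The algebra $\atl_m(\beta)$ is spanned by the crossingless diagrams in an annulus with $m$ nodes on each boundary circle; see \cite{GL98,LM23}. We denote by $\Omega$ the shift by one position and by $e_j$ the usual generators. The \emph{braid transfer matrices} $F$ and $\bar F$ are the central elements obtained by drawing the core of the annulus over and under the $m$ strands. For $m=0$, they are equal. For $m>0$, only two smoothings keep all the through-lines. With a suitable choice of direction for $\Omega$, we have
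\begin{equation}\label{eq:F}
F=A^m\Omega+A^{-m}\Omega^{-1}+\cdots,\qquad \bar F=A^{-m}\Omega+A^{m}\Omega^{-1}+\cdots,
\end{equation}
where the omitted diagrams have fewer through-lines \cite[App.~A]{LM23}. In terms of $z=-A^{-m}\Omega$, the leading terms are $\lambda(zq^m)$ and $\lambda(z)$.

We define $G_0(X,Y)=X-Y$ and
\begin{equation}
G_d(X,Y)=X^2+Y^2-(q^d+q^{-d})XY+(q^d-q^{-d})^2,\qquad d\ge1 .
\end{equation}
A direct expansion gives
\begin{subequations}\label{eq:G}
\begin{align}
G_d\big(X,\lambda(z)\big)&=\big(X-\lambda(zq^d)\big)\big(X-\lambda(zq^{-d})\big),&& d\ge1,\\
\lambda(zq^m)-\lambda(zq^d)&=-(q^m-q^d)(z-z^{-1}q^{-m-d}),&& m,d\in\Z .
\end{align}
\end{subequations}
For $m,d\ge0$, it follows that
\begin{equation}\label{eq:nonzero}
G_d\big(\lambda(zq^m),\lambda(z)\big)\text{ is the zero polynomial if and only if }d=m .
\end{equation}

Given a degree $n$, let $\Ll_n$ be the ring generated by $\Cc$ and by the variables $z_i^{\pm1}$ with $n_i>0$. The assignment $f\otimes h\mapsto f(zq^n)h(z)$ induces an isomorphism
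\begin{equation}\label{eq:Ln}
(\Cc\otimes\Cc)\big/\big\langle G_{n_i}(\gamma_i\otimes1,1\otimes\gamma_i),\ 1\le i\le r+b\big\rangle\simeq\Ll_n .
\end{equation}
Indeed, for $m>0$, the substitution $X=-q^mz-q^{-m}z'$, $Y=-z-z'$ is an invertible linear change of variables, and it turns $G_m(X,Y)$ into $(q^m-q^{-m})^2(1-zz')$.

Let $F_i$ and $\bar F_i$ be the operators of left and right multiplication by $\gamma_i$ on $\Sk$. They all commute.

\begin{Lemma}\label{lem:gr}
The operators $F_i$ and $\bar F_i$ preserve $\Sk_{\le n}$ and $\Sk_{<n}$. The quotient $\Sk_{\le n}/\Sk_{<n}$ is a free $\Ll_n$-module of rank one generated by $\alpha_n$, on which they act as $\lambda(z_iq^{n_i})$ and $\lambda(z_i)$.
\end{Lemma}
\begin{proof}
The two operators insert $F$ and $\bar F$ in the $i$-th annulus. If $n_i=0$, they add a copy of $\gamma_i$. If $n_i>0$, the omitted terms in \eqref{eq:F} lower the $i$-th intersection number and raise none of the others. In this case, we let $z_i$ act by inserting $-A^{-n_i}\Omega$. The Dehn--Thurston theorem states precisely that the resulting module is free on $\alpha_n$.
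\end{proof}

The \emph{symbol} of $a\in\Sk_{\le n}$ is the element $\sigma(a)\in\Ll_n$ such that $a\equiv\sigma(a)\cdot\alpha_n$ modulo $\Sk_{<n}$.

\section{Wenzl--Jones projectors}\label{sec:WJ}

\subsection{Projectors for $\atl_m(\beta)$}

We need the projectors of \cite{LM23} for all the twists at once, and without denominators. We obtain them from the central element
\begin{equation}
\widehat Q_m=\prod_{\substack{0\le d<m\\ d\equiv m\bmod 2}}G_d(F,\bar F)\ \in\ \atl_m(\beta).
\end{equation}

\begin{Lemma}\label{lem:Q}
The element $\widehat Q_m$ annihilates all the diagrams with fewer than $m$ through-lines, and $G_m(F,\bar F)\widehat Q_m=0$. Modulo these diagrams, it equals a Laurent polynomial $D_m(z)$ in $z=-A^{-m}\Omega$, with
\begin{equation}\label{eq:D}
D_m(z)\doteq\prod_{j=1}^{m-1}(z^2q^{2j}-1).
\end{equation}
\end{Lemma}
\begin{proof}
In a diagram with $d$ through-lines, the core can be moved so that it crosses these $d$ lines only. By \eqref{eq:F} and \eqref{eq:nonzero}, $G_d(F,\bar F)$ maps this diagram to a combination of diagrams with fewer through-lines, and to zero if $d\le1$. The first two claims follow by iteration. By \eqref{eq:G}, the factor labelled by $d$ contributes $z^2q^{2j}-1$ for each $j\in\{\frac{m-d}2,\frac{m+d}2\}$, which gives \eqref{eq:D}.
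\end{proof}

In an uncoiled quotient, let $Q_\omega$ be the projector of \cite{LM23} on the one-dimensional module where $\Omega=\omega$. Whenever these projectors are defined, Lemma~\ref{lem:Q} shows that the image of $\widehat Q_m$ is $\sum_\omega D_m(-A^{-m}\omega)\,Q_\omega$. The denominators $\omega^2q^{\pm(m-2\kappa)}-1$ found there are factors of \eqref{eq:D}.

\subsection{Projectors for $\Sk(\Sigma)$}

\begin{Definition}
An element $a\in\Sk$ is \textbf{pure of degree $n$} if $G_{n_i}(F_i,\bar F_i)\,a=0$ for all $i$. The \textbf{ladder operator} $a_n$ is obtained from $\alpha_n$ by inserting $\widehat Q_{n_i}$ in the $i$-th annulus, for each $i\le r$.
\end{Definition}

By Lemma~\ref{lem:Q}, $a_n$ is pure of degree $n$, and its symbol is $D_n=\prod_iD_{n_i}(z_i)$. By \eqref{eq:Ln}, the pure elements of degree $n$ form an $\Ll_n$-module. We denote the action by $\varphi\cdot a$, so that
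\begin{equation}\label{eq:action}
fah=\big(f(zq^n)h(z)\big)\cdot a,\qquad f,h\in\Cc .
\end{equation}

\begin{Lemma}\label{lem:pure}
\begin{enumerate}
\item[(i)] A pure element of degree $n$ lies in $\Sk_{\le n}$. In particular, an element that commutes with all the $\gamma_i$ lies in $\Cc$.
\item[(ii)] Let $y\ne0$ be a combination of multicurves with no component parallel to the boundary. The $\Cc$-bimodule generated by $y$ contains a pure element whose symbol is non-zero and involves only $z_1,\dots,z_r$.
\end{enumerate}
\end{Lemma}
\begin{proof}
Suppose that $m$ is maximal among the degrees that occur in some element. By Lemma~\ref{lem:gr}, $G_d(F_i,\bar F_i)$ multiplies its component of degree $m$ by $G_d(\lambda(z_iq^{m_i}),\lambda(z_i))$. If the element is pure of degree $n$, then \eqref{eq:nonzero} forces $m=n$. This proves (i), since $\Sk_{\le0}=\Cc$.

For (ii), let $n$ be a maximal degree of $y$, and let $K$ bound the entries of all its degrees. We set
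\begin{equation}
a=\prod_{i=1}^r\ \prod_{\substack{0\le d\le K\\ d\ne n_i}}G_d(F_i,\bar F_i)\ y .
\end{equation}
By Lemma~\ref{lem:Q}, $\prod_{d=0}^KG_d(F_i,\bar F_i)$ annihilates $y$ for each $i$, so $a$ is pure of degree $n$. Its symbol is that of the component of $y$ of degree $n$, times polynomials in $z_1^{\pm1},\dots,z_r^{\pm1}$ that are non-zero by \eqref{eq:nonzero}.
\end{proof}

\section{Products of ladder operators}\label{sec:W}

In this section, $n$ is a fixed degree, and products over $i$ run over the indices with $n_i>0$.

\subsection{Reduction to a single polynomial}

We define the operator $E=\prod_iG_{2n_i}(F_i,\bar F_i)$.

\begin{Lemma}\label{lem:E}
If $a$ and $a'$ are pure of degree $n$, then $E(a'a)\in\Cc$.
\end{Lemma}
\begin{proof}
By Lemma~\ref{lem:pure}, it suffices to show that $E(a'a)$ commutes with each $\gamma_i$. This is clear if $n_i=0$. Otherwise, set $m=n_i$ and $u=q^m+q^{-m}$. The linear map $X^jT^kY^l\mapsto\gamma_i^j\,a'\,\gamma_i^k\,a\,\gamma_i^l$ vanishes on the ideal generated by $G_m(X,T)$ and $G_m(T,Y)$. We have
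\begin{subequations}
\begin{align}
G_m(X,T)-G_m(T,Y)&=(X-Y)(X+Y-uT),\\
u^2G_m(X,T)&\equiv G_{2m}(X,Y)\mod (X+Y-uT).
\end{align}
\end{subequations}
This ideal therefore contains $(X-Y)G_{2m}(X,Y)$, which is the required statement.
\end{proof}

For signs $\varepsilon_i=\pm1$ attached to the indices with $n_i>0$, let $z^\varepsilon$ be obtained by replacing $z_i$ by $z_i^{\varepsilon_i}$. We define the $\Cc$-linear map
\begin{equation}\label{eq:tau}
\tau:\Ll_n\to\Cc,\qquad \tau(\varphi)=\sum_\varepsilon\frac{\varphi(z^\varepsilon)}{\delta(z^\varepsilon)},\qquad \delta(z)=\prod_i(z_i-z_i^{-1}).
\end{equation}
In one variable, $\kk[z^{\pm1}]$ is free over $\kk[\lambda(z)]$ with basis $\{1,z\}$, and $\tau(1)=0$, $\tau(z)=1$. The pairing $\tau(\varphi\psi)$ then has Gram determinant $-1$. Taking tensor products, we obtain a basis $\{\varphi_j\}$ of $\Ll_n$ over $\Cc$ and a dual basis $\{\varphi_j^*\}$, so that
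\begin{equation}\label{eq:dual}
\psi=\sum_j\tau(\psi\varphi_j)\,\varphi_j^*,\qquad\psi\in\Ll_n .
\end{equation}

Let $a$ be pure of degree $n$. By Lemma~\ref{lem:E} and \eqref{eq:action}, $\varphi\mapsto E\big(a_n(\varphi\cdot a)\big)$ is a $\Cc$-linear map from $\Ll_n$ to $\Cc$. There is thus a unique $W(a)\in\Ll_n$ such that
\begin{equation}\label{eq:defW}
E\big(a_n(\varphi\cdot a)\big)=\tau\big(W(a)\,\varphi\big),\qquad\varphi\in\Ll_n .
\end{equation}

\subsection{Value of the polynomial}

Each $\ell(n)$ is even. Let $I_\ell(n)$ be the set of odd integers lying between $0$ and $-\ell(n)$, and define
\begin{equation}\label{eq:Wn}
W_n(z)=\prod_i(z_i^2-q^{2n_i})\ \prod_\ell\prod_{s\in I_\ell(n)}(z^\ell-q^s).
\end{equation}

\begin{Proposition}\label{prop:W}
For each pure element $a$ of degree $n$, we have $D_n\,W(a)\doteq\sigma(a)\,W_n$. In particular, $W(a_n)\doteq W_n$.
\end{Proposition}

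The proof is given in Appendix~\ref{app}. The feature of \eqref{eq:Wn} that matters below is that $s$ and $\ell(n)$ have opposite signs in each factor $z^\ell-q^s$.

\section{Ideals and modules}\label{sec:ideals}

\subsection{Translation of the support}

The \emph{support} $Z(N)$ of a $\Cc$-module $N$ is the set of points $p\in(\bar\kk^\times)^{r+b}$ at which its annihilator vanishes. It increases with $N$, and it is invariant under each inversion $p_i\mapsto p_i^{-1}$. By the Nullstellensatz, it is non-empty if $N\ne0$.

\begin{Proposition}\label{prop:ladder}
Let $N$ be a $\Cc$-submodule of an $\Sk$-module. If $p\in Z(N)$ and $W_n(p)\ne0$, then $pq^n\in Z(\Cc\,a_nN)$.
\end{Proposition}
\begin{proof}
Let $f\in\Cc$ annihilate $\Cc\,a_nN$. For $\varphi\in\Ll_n$, the element $E\big(a_n(\varphi\cdot fa_n)\big)$ is a sum of terms $yfa_nh$ with $y\in\Sk$ and $h\in\Cc$, so it annihilates $N$. By \eqref{eq:action} and \eqref{eq:defW}, it equals $\tau(\psi\varphi)$ with $\psi=W(a_n)f(zq^n)$. Thus $\tau(\psi\varphi)$ vanishes at $p$ for all $\varphi$, and \eqref{eq:dual} gives $\psi(p)=0$. By Proposition~\ref{prop:W}, $f(pq^n)=0$.
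\end{proof}

We denote by $T_w=(\bar\kk^\times)^r\times\{w\}$ the set of points with boundary coordinates $w$. We say that a form $\ell$ is \emph{active} at $p$ if $p^\ell=q^{s_\ell}$ for an odd integer $s_\ell$.

\begin{Lemma}\label{lem:cone}
Let $w$ be non-resonant and $p\in T_w$. There exists $y\in\Q^r\times\{0\}$ such that $\ell(y)=s_\ell$ for every active form $\ell$.
\end{Lemma}
\begin{proof}
Since $q$ has infinite order and $\Q$ is divisible, there is a homomorphism $\nu:\bar\kk^\times\to\Q$ with $\nu(q)=1$. The vector $\xi$ with entries $\xi_i=\nu(p_i)$ satisfies $\ell(\xi)=s_\ell$ for the active forms. For a closed surface, we simply take $y=\xi$.

In general, call an index $i$ \emph{integral} if $p_i^2\in q^{2\Z}$. By \eqref{eq:nonres}, $\xi_i=0$ for each integral index $i>r$. We set $y=\xi-\eta$, where $\eta$ must satisfy
\begin{equation}
\eta_i=\xi_i\ \text{ for }i>r,\qquad \eta_i=0\ \text{ for integral }i,\qquad \ell(\eta)=0\ \text{ for active }\ell .
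\end{equation}
The unknowns are the $\eta_i$ with $i\le r$ not integral. If two of the forms \eqref{eq:forms} are active, their sum or difference is $\pm2x_i$ for some cuff $i$. This index is then integral, so the two forms impose the same equation. We therefore keep one active form $\ell_v$ for each pair of pants $v$ that has one.

Consider a combination $\sum_v\mu_v\ell_v$ in which all the unknowns cancel, with $\mu_v=0$ if $v$ has no active form. The system is solvable if each such combination vanishes on the prescribed values. A curve $\gamma_i$ with $i\le r$ appears twice as a cuff, and each appearance contributes $\pm\mu_v$ to the coefficient of $x_i$. The cancellation thus persists if we keep only the terms with a given value of $|\mu_v|$, and we may assume that $\mu_v\in\{-1,0,1\}$.

The combination is then $\sum_j\epsilon_jx_{r+j}$ with $\epsilon_j\in\{-1,0,1\}$, plus an integer combination of the $x_i$ with $i\le r$ integral. Evaluating its monomial at $p$ and squaring, we find $\prod_jw_j^{2\epsilon_j}\in q^{2\Z}$. By \eqref{eq:nonres}, this product equals $1$. Applying $\nu$ gives $\sum_j\epsilon_j\xi_{r+j}=0$, as required.
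\end{proof}

\begin{Proposition}\label{prop:box}
Let $w$ be non-resonant and $v$ be a non-zero vector in an $\Sk_w$-module. There exist a finite-dimensional subspace $U\subset\Sk$ containing $1$ and an integer $\kappa$ with the following property. For each $K\ge1$, the support $Z(\Cc\,U^{\kappa K}v)$ contains a set $B_1\times\dots\times B_r\times\{w\}$ with $|B_i|=K$ for all $i$.
\end{Proposition}
\begin{proof}
The boundary coordinates of a point of $Z(\Cc v)$ are $w_j^{\pm1}$, so there exists $p\in Z(\Cc v)\cap T_w$. Let $y$ be given by Lemma~\ref{lem:cone}. Changing the sign of a variable permutes the forms \eqref{eq:forms} up to signs. After inverting some of $p_1,\dots,p_r$, we may therefore assume that $y_i\ge0$ for all $i$. The cone
\begin{equation}
\mathcal K=\big\{x\in\mathbb R_{>0}^r\times\{0\}\ \big|\ s_\ell\,\ell(x)>0\text{ for every }\ell\text{ active at }p\big\}
\end{equation}
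is open in $\mathbb R^r$. It is non-empty, because it contains a small perturbation of $y$.

We choose linearly independent vectors $n^{(1)},\dots,n^{(r)}\in\mathcal K$ with even entries. We then choose $n^{(0)}\in\mathcal K$ with even entries so large that, for all $i\le r$,
\begin{equation}\label{eq:large}
p_i^2\ne q^{2n_i^{(0)}},\qquad p_i^2q^{2j}\ne q^{2n_i^{(t)}}\quad\text{for all }j\ge n_i^{(0)}\text{ and }t\ge1 .
\end{equation}
All these vectors are degrees. By \eqref{eq:large} and the definition of $\mathcal K$, we have $W_{n^{(0)}}(p)\ne0$.

Next, let $m=n^{(0)}+\sum_{t\ge1}k_tn^{(t)}$ with $k_t\in\Z_{\ge0}$. Since $\ell(m)$ is even, the forms active at $pq^m$ are those active at $p$. Their exponents $s_\ell+\ell(m)$ have the sign of $s_\ell$, which is also the sign of $\ell(n^{(t)})$. They are thus not in $I_\ell(n^{(t)})$. Together with \eqref{eq:large}, this gives $W_{n^{(t)}}(pq^m)\ne0$ for all $t\ge1$.

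Let $U$ be spanned by $1$ and by the elements $a_{n^{(t)}}h$, where $0\le t\le r$ and $h$ is a square-free monomial in $\gamma_1,\dots,\gamma_r$. Because $G_d(X,Y)$ is monic and quadratic in $Y$ for $d\ge1$, purity gives $\Cc\,a_{n^{(t)}}\Cc\subset\Cc\,U$. Applying Proposition~\ref{prop:ladder} repeatedly, we obtain
\begin{equation}
pq^m\in Z\big(\Cc\,U^{1+k_1+\dots+k_r}v\big).
\end{equation}

Finally, there are integers $d\ge1$ and $\mu_{it}$ such that $\sum_{t\ge1}\mu_{it}n^{(t)}$ is $d$ times the $i$-th unit vector. Set $\mu=\max|\mu_{it}|$ and take $k_t=r\mu K+\sum_ij_i\mu_{it}$ with $0\le j_i<K$. Then $0\le k_t\le2r\mu K$, and $m$ runs over a translate of $\{0,d,\dots,(K-1)d\}^r$. As $q$ has infinite order, the claim holds with $\kappa=2r^2\mu+1$.
\end{proof}

\subsection{Two-sided ideals}

\begin{Proposition}\label{prop:simple}
If $w$ is non-resonant, then $\Sk_w$ is simple. In particular, if $A$ is not a root of unity, the skein algebra of every closed oriented surface of genus $g\ge2$ is simple.
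\end{Proposition}
\begin{proof}
Suppose that $\Sk_w$ has a non-zero proper ideal, and let $J$ be its preimage in $\Sk$. The elements of $J\cap\Cc$ annihilate the non-zero $\Sk_w$-module $\Sk/J$. By Proposition~\ref{prop:box}, they vanish on arbitrarily large product sets in $T_w$, and hence on all of $T_w$.

On the other hand, $J$ contains a non-zero combination of multicurves with no component parallel to the boundary. By Lemma~\ref{lem:pure}, it contains a pure element $a$, of some degree $n$, whose symbol is not identically zero on $T_w$. By \eqref{eq:defW}, $\tau(W(a)\varphi)$ lies in $J\cap\Cc$ for all $\varphi$. It follows from \eqref{eq:dual} that $W(a)$ vanishes on $T_w$. By Proposition~\ref{prop:W}, so does $\sigma(a)W_n$.

However, a factor $z^\ell-q^s$ appears in $W_n$ only if $\ell(n)\ne0$, in which case $z^\ell$ is not constant on $T_w$. Thus no factor of $\sigma(a)W_n$ vanishes identically on the irreducible variety $T_w$. This is a contradiction.
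\end{proof}

\begin{Corollary}\label{cor:faithful}
Let $\Sigma$ be a boundary component of genus $g\ge2$ of a compact oriented three-manifold $M$. If the skein module of $M$ over $\kk$ is non-zero, then $\Sk(\Sigma)$ acts faithfully on it. This holds in particular whenever $M$ embeds in $S^3$.
\end{Corollary}
\begin{proof}
The annihilator of a non-zero module is a proper ideal. If $M\subset S^3$, the Kauffman bracket defines a linear form on the skein module that equals $1$ on the empty link.
\end{proof}

\begin{Corollary}
For a surface with boundary, every non-zero two-sided ideal of $\Sk$ contains a non-zero polynomial in the boundary curves.
\end{Corollary}
\begin{proof}
After inverting all these polynomials, we obtain an algebra $\Sk_w$ over the field $\kk(\gamma_{r+1},\dots,\gamma_{r+b})$, in which $\Sk$ embeds. The weights $w_j$ are algebraically independent over $\kk$, and hence non-resonant. The localised ideal therefore contains $1$, and it remains to clear the denominators.
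\end{proof}

\subsection{Growth of the modules}

The Gelfand--Kirillov dimension of a module is the supremum of
\begin{equation}
\limsup_{K\to\infty}\frac{\log\dim U^Kv}{\log K}
\end{equation}
over its vectors $v$ and over the finite-dimensional subspaces $U$ of the algebra that contain $1$. The next result is the analogue of Bernstein's inequality for the Weyl algebras. Related notions of holonomicity were used for skein modules in \cite{GJS23,JR25}.

\begin{Proposition}\label{prop:GK}
If $w$ is non-resonant, every non-zero $\Sk_w$-module has Gelfand--Kirillov dimension at least $r=3g-3+b$. For a closed surface, the bound is attained by the skein module of a handlebody.
\end{Proposition}
\begin{proof}
Take $v\ne0$, and $U$ and $\kappa$ as in Proposition~\ref{prop:box}. We enlarge $U$ so that it contains each $\gamma_i$. Set $V=U^{2\kappa K}v$, so that $Z(\Cc V)$ contains a product set $B$ with $|B_i|=2K$.

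For $p\in B$, the vectors of $V$ annihilated by some $f\in\Cc$ with $f(p)\ne0$ form a subspace. It is proper, because $V$ is finite dimensional and $p\in Z(\Cc V)$. As $\kk$ is infinite, some $u\in V$ lies outside all these subspaces. The annihilator of $u$ in $\Cc$ then vanishes on $B$.

Each set $\lambda(B_i)$ has at least $K$ elements. A non-zero polynomial of degree less than $K$ in each of $\gamma_1,\dots,\gamma_r$ thus does not vanish on $B$, and does not annihilate $u$. We conclude that $\dim U^{(2\kappa+r)K}v\ge K^r$.

For the handlebody, \eqref{eq:range} below shows that $U^Kv$ lies in the span of the basis vectors whose $r$ colours are $O(K)$. Its dimension is therefore $O(K^r)$.
\end{proof}

\section{Conclusion}\label{sec:concl}

We have shown that the skein algebra of a closed surface of genus $g\ge2$ is simple whenever $A$ is not a root of unity, and that its modules satisfy a sharp Bernstein inequality. In particular, every non-zero homomorphism from this algebra is injective, and it has no non-zero finite-dimensional modules.

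For surfaces with boundary, \eqref{eq:nonres} is only a sufficient condition. Some condition is needed: for the four-holed sphere with all $w_j=q$, filling in the holes gives a one-dimensional module. The condition is not necessary, as the one-holed torus with $w_1=q$ gives the skein algebra of the closed torus \cite{BP00}, which is simple over $\mathbb C$. We have not determined the exact set of weights for which $\Sk_w$ is simple. This would presumably require the residues of the uncoiled projectors at their poles, whereas we only used the location of these poles.

\appendix
\section{Proof of the product formula}\label{app}

In this appendix, we prove Proposition~\ref{prop:W} by evaluating \eqref{eq:defW} on the skein module of a handlebody. Products over $i$ run over the indices with $n_i>0$ unless stated otherwise.

\paragraph{The handlebody module.}
Let $H$ be a thickening of the trivalent graph dual to the pants decomposition, with one leg for each boundary component. Then $\Sigma$ is $\partial H$ with one disc removed at the end of each leg. A colouring $c\in\Z_{\ge0}^{r+b}$ is \emph{admissible} if each $\ell(c)$ is even and non-negative. It defines a skein $v_c$, made of $c_i$ strands along the $i$-th edge that carry the ordinary Wenzl--Jones projector $P_{c_i}$ and are joined without crossings at the vertices. We write
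\begin{equation}
x_i=c_i+1,\qquad z_i=q^{x_i}.
\end{equation}
We use the following standard facts \cite{Li93,KL94,BHMV95}. They hold over the ring $\Z[A^{\pm1}]$ with all the $[m]$, $m\ge1$, inverted. We compute over this ring and then specialise to $\kk$.

\begin{enumerate}
\item[(H1)] The skeins $v_c$ form a basis of an $\Sk$-module, and $\gamma_iv_c=\lambda(z_i)v_c$. A skein of this module that meets the meridian disc of the $i$-th edge in $m$ strands is a combination of the $v_c$ with $c_i\le m$. We write $a\,v_c=\sum_{c'}a(c',c)\,v_{c'}$.

\item[(H2)] For each multicurve $\alpha$, we have $\alpha(c,c')\,\mathcal N(c)=\overline{\alpha(c',c)}\,\mathcal N(c')$, where the bar exchanges $A$ and $A^{-1}$. Here
\begin{equation}
\mathcal N(c)=\frac{\prod_{\text{pants}}\theta(c_i,c_j,c_k)}{\prod_{i=1}^r(-1)^{c_i}[x_i]},\qquad
\theta(c_i,c_j,c_k)=(-1)^{\frac{c_i+c_j+c_k}2}\,\frac{\prod_\ell\big[\frac{\ell(x)-1}2\big]!}{[c_i]!\,[c_j]!\,[c_k]!},
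\end{equation}
and the last product runs over the four forms \eqref{eq:forms}. This expresses that multicurves are self-adjoint for the pairing obtained by doubling $H$. The norms are computed in \cite[Sect.~4]{BHMV95} at infinitely many roots of unity, which gives the identity in $\Q(A)$.

\item[(H3)] A framed braid acts on $P_m$ by a power of $A$, up to a sign. Taking one strand once around $m$ strands that carry $P_m$ has the eigenvalues $q^m$ and $q^{-m-2}$ on the two fusion channels. Up to mirror image, this braid therefore equals
\begin{equation}\label{eq:clasp}
q^m\,(P_m\otimes1)+q^{-1}(q^m-q^{-m})\,(P_m\otimes1)\,e_m\,(P_m\otimes1).
\end{equation}
\end{enumerate}

It follows from (H1) and (H2) that
\begin{equation}\label{eq:range}
a(c',c)=0\quad\text{for }a\in\Sk_{\le n},\text{ unless }|c_i'-c_i|\le n_i\text{ for all }i .
\end{equation}

\paragraph{The raising coefficient.}
Assume that $c$ and $c+n$ are admissible. We claim that
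\begin{equation}\label{eq:raise}
\alpha_n(c+n,c)=\pm A^{t}\prod_{\ell:\,\ell(n)<0}\ \prod_{s\in I_\ell(n)}(q-q^{-1})\Big[\frac{\ell(x)-s}2\Big]
\end{equation}
for some integer $t$. The sign and $t$ may depend on $c$.

We cut $H$ along meridian discs on both sides of each annulus. The skein $\alpha_nv_c$ meets the discs of the $i$-th edge in $c_i+n_i$ strands. Since $1-P_m$ is a combination of diagrams with fewer than $m$ through-lines, (H1) shows that inserting $P_{c_i+n_i}$ on these discs does not change the coefficient of $v_{c+n}$. These projectors absorb those of $v_c$. Between the two discs of an edge, the strands form a braid, which contributes a signed power of $A$. It remains to evaluate the ball attached to each pair of pants.

An arc of $\alpha_n$ that joins two different cuffs is parallel to one of the three bundles of strands of the vertex. If $\ell(n)\ge0$ for the four forms, then all the arcs are of this kind. Up to braids on the discs, the ball then contains the vertex of $v_{c+n}$.

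Otherwise, exactly one form is negative on $n$, say $\ell=-x_i+x_j+x_k$ with $\ell(n)=-2\rho$. There are then $\rho$ further arcs, which join the cuff $i$ to itself and separate the two other cuffs. Each of them goes once around the bundle of $m=\frac{\ell(x)-1}2$ strands that joins the discs $j$ and $k$. We pull a projector $P_m$ out of the disc $j$ and apply \eqref{eq:clasp} to one of these arcs.

The first term leaves an arc returning to the projector on the disc $i$, so it vanishes. In the second term, the two copies of $P_m$ slide along the bundle and are absorbed on the discs $j$ and $k$. One strand of the bundle is now cut, and its two halves end on the disc $i$. A braid on this disc frees them from the remaining arcs. We recover the same configuration with $m$ and $\rho$ lowered by one, times $q^m-q^{-m}$ and a signed power of $A$. Repeating this $\rho$ times produces $\prod_{h=0}^{\rho-1}(q^{m-h}-q^{h-m})$. This is \eqref{eq:raise}, with $s=2h+1$.

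\paragraph{The product of the extreme coefficients.}
By (H2), we have
\begin{equation}
\alpha_n(c,c+n)\,\alpha_n(c+n,c)=\overline{\alpha_n(c+n,c)}\;\alpha_n(c+n,c)\,\frac{\mathcal N(c+n)}{\mathcal N(c)},
\end{equation}
and the undetermined factor $\pm A^t$ drops out. The factorial attached to $\ell$ contributes $\prod_{s\in I_\ell(n)}\big[\frac{\ell(x)-s}2\big]$ to the ratio of norms if $\ell(n)\ge0$. It contributes the inverse of this product if $\ell(n)<0$, and in this case \eqref{eq:raise} supplies its square. Moreover, each $[c_i]!$ with $i\le r$ appears in two theta factors, counted with multiplicity. We obtain
\begin{equation}\label{eq:product}
\alpha_n(c,c+n)\,\alpha_n(c+n,c)=C_n\,\frac{\prod_\ell\prod_{s\in I_\ell(n)}\big[\frac{\ell(x)-s}2\big]}{\prod_i\Big([x_i]\,[x_i+n_i]\prod_{j=1}^{n_i-1}[x_i+j]^2\Big)},
\end{equation}
where $C_n$ is a signed power of $q-q^{-1}$ that does not depend on $c$.

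\paragraph{End of the proof.}
Let $a$ be pure of degree $n$. By \eqref{eq:range}, the coefficient in position $(c+n,c)$ vanishes on $\Sk_{<n}$. The operators $F_i$ and $\bar F_i$ multiply it by $\lambda(z_iq^{n_i})$ and $\lambda(z_i)$. For the coefficient in position $(c,c+n)$, these two scalars are exchanged. Since each $G_d$ is symmetric up to a sign, we find
\begin{equation}\label{eq:symbols}
a(c+n,c)=\sigma(a)(z)\,\alpha_n(c+n,c),\qquad a_n(c,c+n)=\pm D_n(z)\,\alpha_n(c,c+n),
\end{equation}
with a sign that depends only on $n$.

We choose $f\in\Cc$ that equals $1$ at $zq^n$ and vanishes at two finite sets of points: those attached to the other colourings $c'\le c+n$, and the points $z^\varepsilon q^n$ with $\varepsilon\ne(1,\dots,1)$. This is possible because $\lambda(q^j)=\lambda(q^k)$ only for $j=\pm k$. We now take $\varphi=f(zq^n)$ in \eqref{eq:defW} and compare the coefficients in position $(c,c)$. A single term survives on each side:
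\begin{equation}\label{eq:compare}
a_n(c,c+n)\,a(c+n,c)\prod_iG_{2n_i}\big(\lambda(z_i),\lambda(z_i)\big)=\frac{W(a)(z)}{\delta(z)} .
\end{equation}
By \eqref{eq:G}, we have $G_{2m}(\lambda(z),\lambda(z))\doteq(z^2q^{2m}-1)(z^2-q^{2m})$.

We substitute \eqref{eq:product} and \eqref{eq:symbols} in \eqref{eq:compare}, and multiply by $\delta D_n$. The factors $[x_i]$ cancel against $\delta$, and the factors $[x_i+n_i]$ against $z_i^2q^{2n_i}-1$. By \eqref{eq:D}, the double poles $[x_i+j]^2$ cancel against $D_n^2$. The remaining factors satisfy
\begin{equation}
\Big[\frac{\ell(x)-s}2\Big]^2=\frac{(z^\ell-q^s)^2}{z^\ell q^s(q-q^{-1})^2}.
\end{equation}
Hence $(D_nW(a))^2$ equals $(\sigma(a)W_n)^2$ times a fixed non-zero multiple of a monomial, at all the points $z_i=q^{c_i+1}$ with $c$ and $c+n$ admissible.

These colourings include arbitrarily large boxes of even vectors near the diagonal, so the points are Zariski dense. The identity therefore holds between Laurent polynomials. Unique factorisation then gives $D_nW(a)\doteq\sigma(a)W_n$. For $a=a_n$, we have $\sigma(a_n)=D_n\ne0$, and so $W(a_n)\doteq W_n$. This completes the proof of Proposition~\ref{prop:W}.

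\end{document}
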